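# Height records and the dynamical Mordell–Lang problem on surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of Xie's theorem that a projective surface automorphism with $\lambda_1>1$ has the dynamical Mordell–Lang property in every characteristic. It uses one dimension count and the basic properties of Weil heights. The idea is to look only at the times when the height along the orbit sets a record. The same argument proves the property for every dominant rational surface map with $\lambda_1>\lambda_2$.

## 1. Results and previous work

Let $\mathbf k$ be an algebraically closed field of any characteristic. Varieties are integral and may be singular. Line bundles are written additively.

Let $f$ be a dominant rational self-map of a projective surface $X$ over $\mathbf k$, and fix a very ample line bundle $H$ on $X$. Put
$$\delta_n=((f^n)^*H\cdot H),\qquad \lambda_1(f)=\lim_{n\to\infty}\delta_n^{1/n},\qquad \lambda_2(f)=[\mathbf k(X):f^*\mathbf k(X)],$$
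where $\delta_n$ is computed on the graph of $f^n$.

An *orbit* is a sequence $(x_n)_{n\ge0}$ of $\mathbf k$-points in the domain of $f$ with $x_{n+1}=f(x_n)$. The map $f$ has the *DML property* if, for every orbit and every closed set $V\subseteq X$, the return set $\{n:x_n\in V\}$ is a finite union of arithmetic progressions. Singletons count as progressions.

**Theorem A** (Xie [10, Theorem 1.4]). *Every automorphism $f$ of a projective surface over $\mathbf k$ with $\lambda_1(f)>1$ has the DML property.*

**Previous proofs.** In characteristic zero, Theorem A follows from the $p$-adic theorem of Bell, Ghioca and Tucker on étale maps [1]. I know of two proofs in arbitrary characteristic.

* Xie [10] resolves the singularities of $X$ and studies two nef eigenclasses of $f^*$ by the Hodge index theorem and Galois conjugation. He constructs their canonical heights, using an upper bound for arithmetic degrees. He then inducts on the transcendence degree, using parameter spaces of sections.
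* Xie and Yang [12, Theorem 1.1 and Corollary 1.3] prove a more general result on endomorphisms. They avoid the induction by using heights with the Northcott property over finitely generated fields. Their proof uses spectral theorems for $f^*$, Galois conjugation, and a reduction through the Albanese variety.

**What is new.** The proof in §3 uses no resolution of singularities, eigenclasses, Hodge index theorem, Galois conjugation, canonical heights, Albanese variety or specialization. Its three standard inputs are stated in §2, and all three are proved in this paper.

Several ingredients come from earlier work. Three-term height relations go back to Silverman [6]. Deriving three-term inequalities from a big divisor, by Siu's criterion, is a method of Wang and Matsuzawa–Wang [7, 4], developed further by Xie [11]. Comparing two heights on a curve is taken from [10, 12], and working with Northcott heights is taken from [12].

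The known difficulty with such an inequality is that it may fail on an exceptional curve. Showing that the orbit eventually avoids that curve is itself a DML problem; see the introduction of [11]. The new step is a record argument that breaks this circle. It also gives a stronger theorem.

**Theorem B.** *Every dominant rational self-map $f$ of a projective surface over $\mathbf k$ with $\lambda_1(f)>\lambda_2(f)$ has the DML property. In particular, every birational surface map with $\lambda_1(f)>1$ does.*

To my knowledge, Theorem B is new even in characteristic zero. Under its hypothesis, the conclusion was known for endomorphisms of projective surfaces [12] and for birational endomorphisms of $\mathbb A^2$ ([8], [10, Theorem 1.5]). In characteristic zero it was also known for étale endomorphisms [1] and for polynomial endomorphisms of $\mathbb A^2$ (see [9]).

The strict inequalities cannot be dropped. Over $\overline{\mathbb F_p(t)}$, the automorphism $(u,v)\mapsto(tu,(1-t)v)$ of $\mathbb P^1\times\mathbb P^1$ has $\lambda_1=\lambda_2=1$. As is well known, the orbit of $(1,1)$ meets the curve $u+v=1$ exactly at the times $1,p,p^2,\dots$.

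## 2. Three standard facts

### Reduction to dense orbits

Call an irreducible curve $C$ *periodic* if some iterate $f^r$, $r\ge1$, is defined at the generic point of $C$ and maps $C$ into itself. "Dense" means Zariski dense in $X$.

**Lemma 1.** *Let $(x_n)$ be an orbit of $f$.*

*(a) If it is not dense, its return sets are finite unions of arithmetic progressions.*

*(b) If it is dense, so is $(x_{i+rn})_{n\ge0}$ for all $i\ge0$ and $r\ge1$. In particular, the $x_n$ are distinct and none lies on a periodic curve.*

*Proof.* (a) We may assume the $x_n$ are distinct, since otherwise the orbit is eventually periodic. Let $Z_1,\dots,Z_s$ be the one-dimensional components of its closure. Each $Z_i$ contains infinitely many $x_n$, so $f$ maps it, where defined, nonconstantly into some $Z_{\tau(i)}$. For large $n$, the point $x_n$ lies on exactly one component $Z_{i(n)}$, and $i(n+1)=\tau(i(n))$. Thus $i(n)$ is eventually periodic. This suffices, because a closed set either contains $Z_i$ or meets it in a finite set.

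(b) Since $X$ is irreducible, some residue class modulo $r$ gives a dense subsequence. Applying $f$ preserves density, and so does deleting finitely many terms. ∎

Consequently, to prove that $f$ has the DML property, it suffices to find an iterate $g=f^N$ such that

$$\text{every dense } g\text{-orbit has only finitely many points on each irreducible curve.}\tag{$*$}$$

### A dimension count

This is the surface case of Siu's criterion [2, Theorem 2.2.15].

**Lemma 2.** *Let $A,B$ be globally generated line bundles on a projective surface $Y$ with $A^2>2A\cdot B$. Then $q(A-B)$ has a nonzero section for some $q\ge1$.*

*Proof.* Choose $\Delta\in|B|$. A general section of $B$ is not a zero divisor on $\Delta$, so $h^0(\Delta,qA-jB)\le h^0(\Delta,qA)$ for $j\ge0$. The restriction sequences to $\Delta$ for $j=0,\dots,q-1$, together with asymptotic Riemann–Roch, give
$$h^0(Y,qA-qB)\ \ge\ h^0(Y,qA)-q\,h^0(\Delta,qA)\ =\ \tfrac12(A^2-2A\cdot B)\,q^2+O(q).$$
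The right side is positive for large $q$. ∎

### Weil heights

Let $K$ be a field finitely generated over its prime field. To each line bundle $L$ on a projective $K$-variety $Y$ one can attach a function $h_L:Y(K)\to\mathbb R$, defined up to a bounded function, with the following properties.

* **(H1)** $h_{L+M}=h_L+h_M+O(1)$, and $h_{\varphi^*L}=h_L\circ\varphi+O(1)$ for every $K$-morphism $\varphi$ of projective varieties.
* **(H2)** If $s$ is a section of a positive multiple of $L$, then $h_L$ is bounded below on $\{s\ne0\}$.
* **(H3)** (Northcott) If $L$ is ample, then $\{y\in Y(K):h_L(y)\le c\}$ is finite for every $c$.

In positive characteristic these are classical Weil heights (see [12, §2.2]). In characteristic zero they are due to Moriwaki [5]. The appendix gives an elementary construction for both cases.

## 3. Proof of Theorem A

**Step 1. One divisor gives two inequalities.** There is an $N\ge1$ with $\delta_{2N}>6\delta_N$. Otherwise $\delta_{2^j}\le6^j\delta_1$ for all $j$, which forces $\lambda_1(f)\le1$. Put
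$$g=f^N,\qquad A=g^*H+(g^{-1})^*H.$$
Then
$$A^2=2H^2+2\delta_{2N}>12\delta_N=2A\cdot(3H).$$
By Lemma 2, a positive multiple of $A-3H$ has a nonzero section $s$. Let $E$ be its zero set, and write $\deg C=H\cdot C$. For every irreducible curve $C\not\subseteq E$ we have $(A-3H)\cdot C\ge0$, that is,
$$\deg g(C)+\deg g^{-1}(C)\ge3\deg C.\tag{1}$$

To prove $(*)$, fix a dense $g$-orbit $(x_n)$ and an irreducible curve $V$. Choose a finitely generated field $K\subseteq\mathbf k$ over which $X,g,H,s,x_0,V$ and the components of $E$ are defined. Put $h=h_H$. By (H1) and (H2), there is a constant $c$ such that
$$h(x_{n+1})+h(x_{n-1})\ge3h(x_n)-c\qquad\text{whenever } n\ge1 \text{ and } x_n\notin E.\tag{2}$$

Call $x_n$ a **record** if $h(x_n)\ge h(x_j)$ for all $0\le j\le n$. By (H3), $h(x_n)\to\infty$, so there are infinitely many records.

**Step 2. Only finitely many records lie on $E\cup V$.** Let $C$ be $V$ or a component of $E$. We may assume that $C$ meets the orbit, so it is not periodic by Lemma 1(b). The curves $g^{-m}(C)$, $m\ge0$, are therefore distinct, and only finitely many lie in $E$. By (1), their degrees $d_m\ge1$ satisfy
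$$d_{m-1}+d_{m+1}\ge3d_m\qquad\text{for all large } m.$$
They are unbounded, since a finite $\ell=\limsup d_m\ge1$ would satisfy $2\ell\ge3\ell$.

Fix $m$ with $d_m>d_0$. The line bundle $((g^{-m})^*H-H)|_C$ has degree $d_m-d_0>0$, so it is ample. By (H1) and (H3), only finitely many $y\in C(K)$ satisfy
$$h(g^{-m}(y))-h(y)\le0.$$
Every record $y=x_n\in C$ with $n\ge m$ satisfies this inequality. So $C$ contains only finitely many records.

**Step 3. Eventually every point is a record.** Let $x_n$ be a record with $n$ sufficiently large. Then $h(x_n)\ge c$, and $x_n\notin E$ by Step 2. Hence (2) gives
$$h(x_{n+1})\ \ge\ 3h(x_n)-h(x_{n-1})-c\ \ge\ 2h(x_n)-c\ \ge\ h(x_n).$$
So $x_{n+1}$ is also a record. By induction, all but finitely many $x_n$ are records. By Step 2, only finitely many $x_n$ lie on $V$. This proves $(*)$, and hence Theorem A. ∎

## 4. Proof of Theorem B

This section is not needed for Theorem A. We follow the same three steps, using a graph to handle indeterminacy and using the orbit to select preimages of curves.

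**Step 1.** The numbers $u_n=\delta_n/\lambda_2(f)^n$ grow exponentially. As before, there is an $N$ with $u_{2N}>6u_N$. Put $g=f^N$ and $e=\lambda_2(f)^N=\lambda_2(g)$. Then $\delta_{2N}>6e\delta_N$.

Let $\Gamma\subseteq X^3$ be the closure of the image of $y\mapsto(y,g(y),g^2(y))$. Denote its projections by $p_0,p_1,p_2$, and put $H_i=p_i^*H$. The maps $(p_0,p_1)$ and $(p_0,p_2)$ are birational onto the graphs of $g$ and $g^2$. The map $(p_1,p_2)$ has degree $e$ onto the graph of $g$. Therefore
$$H_0\cdot H_1=\delta_N,\qquad H_0\cdot H_2=\delta_{2N},\qquad H_1\cdot H_2=e\delta_N.$$
For $A=H_2+eH_0$ and $B=3eH_1$ we obtain
$$A^2\ge2e\delta_{2N}>12e^2\delta_N=2A\cdot B.$$
By Lemma 2, a positive multiple of $A-B$ has a nonzero section $s$. The set $E=p_1(\{s=0\})$ is closed in $X$ and has dimension at most one.

Fix a dense $g$-orbit $(x_n)$. Choose a finitely generated field $K$ over which $X,g,H,s,x_0$ are defined, and put $h=h_H$. Applying (H1) and (H2) at the points $(x_{n-1},x_n,x_{n+1})\in\Gamma(K)$ gives a constant $c$ with
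$$h(x_{n+1})+e\,h(x_{n-1})\ge3e\,h(x_n)-c\qquad\text{whenever } n\ge1\text{ and }x_n\notin E.\tag{3}$$
Define records as before. Again $h(x_n)\to\infty$, and there are infinitely many records.

**Step 2. Each irreducible curve contains only finitely many records.** Suppose that an irreducible curve $C_0$ contains records $x_n$ for all $n$ in an infinite set $S_0$. We construct irreducible curves $C_m$ and infinite sets $S_0\supseteq S_1\supseteq\cdots$ such that
$$n\ge m\quad\text{and}\quad x_{n-m}\in C_m\qquad\text{for all } n\in S_m.$$
Given $C_m$ and $S_m$, consider the points $x_{n-m-1}$ with $n\in S_m$ and $n>m$. They lie in the preimage of $C_m$, which is not dense because $g$ is dominant. So infinitely many of them lie on one irreducible curve. This defines $C_{m+1}$ and $S_{m+1}$.

Since the $x_n$ are distinct, $g$ maps $C_{m+1}$ dominantly to $C_m$. By Lemma 1(b) no $C_m$ is periodic, so the $C_m$ are distinct. Let $t_m$ be the degree of $g^m:C_m\dashrightarrow C_0$, and put
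$$d_m=(H\cdot C_m)/t_m.$$
These numbers have three properties.

*(i) $d_m\le d_0$ for all $m$.* The points $(x_{n-m},x_n)$, $n\in S_m$, lie on the graph $G\subseteq C_m\times C_0$ of $g^m|_{C_m}$. The curve $G$ is the closure of these $K$-points, so it is defined over $K$. At each of them $h(x_{n-m})-h(x_n)\le0$, because $x_n$ is a record. By (H1) and (H3), the bundle $\mathrm{pr}_1^*H-\mathrm{pr}_2^*H$ is not ample on $G$. Its degree $t_m(d_m-d_0)$ is therefore at most $0$.

*(ii) $d_{m-1}+e\,d_{m+1}\ge3e\,d_m$ for large $m$.* Lift $C_{m+1}$ to a curve $\widetilde C\subseteq\Gamma$ by $y\mapsto(y,g(y),g^2(y))$. For large $m$ we have $p_1(\widetilde C)=C_m\not\subseteq E$, so $s$ does not vanish identically on $\widetilde C$. The projection formula gives
$$0\le(A-B)\cdot\widetilde C=t_{m+1}\,(d_{m-1}+e\,d_{m+1}-3e\,d_m).$$

*(iii) There is an $\varepsilon>0$ with $d_m\ge\varepsilon e^{-m}$ for all $m$.* Over some dense open set $U\subseteq X$, the map $g$ is finite and flat of degree $e$. All but finitely many $C_m$ meet $U$. For these, the fibre over the generic point of $C_m$ has degree $e$ and contains the generic point of $C_{m+1}$. Hence $t_{m+1}/t_m\le e$ for large $m$. Since $d_m\ge1/t_m$, the claim follows.

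By (i), $M_m=\sup_{j\ge m}d_j$ is finite. By (ii), $3eM_m\le M_{m-1}+eM_m$ for large $m$. Thus $M_m=O((2e)^{-m})$, which contradicts (iii).

**Step 3.** A record $x_n$ with $n$ large lies outside $E$ by Step 2. So (3) gives
$$h(x_{n+1})\ge2e\,h(x_n)-c\ge h(x_n).$$
By induction, all but finitely many $x_n$ are records. Step 2 now proves $(*)$, and hence Theorem B. ∎

## Appendix. An elementary construction of the heights

This is Weil's construction, applied to the product formula given by Mahler measure. It is a concrete version of the heights of [5], and no novelty is claimed for it.

**A product formula.** Write $K$ as an extension of finite degree $d$ of $F=\operatorname{Frac}R$, where $R$ is $\mathbb Z[T_1,\dots,T_r]$ or $\mathbb F_p[T_1,\dots,T_r]$.

In characteristic zero, let $\Omega$ be the set of points of the unit torus in $\mathbb C^r$ whose coordinates are algebraically independent over $\mathbb Q$. It has Haar measure $1$, and is a point if $r=0$. In characteristic $p$, let $\Omega=\emptyset$. For $0\ne P\in R$ put
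$$w(P)=\deg P+\int_\Omega\log|P(z)|\,dz.$$
In characteristic zero, the integral is nonnegative by Jensen's formula. Moreover, Mahler's inequality [3] bounds the absolute value of each coefficient of $P$ by $2^{r\deg P}\exp\int_\Omega\log|P|$. So in every characteristic $w\ge0$, $w(PQ)=w(P)+w(Q)$, and each set $\{P:w(P)\le c\}$ is finite.

Form a measure space of absolute values $v$ on $F$ from:

* $|a|_\pi=\exp(-w(\pi)\operatorname{ord}_\pi a)$, with mass $1$, for each prime element $\pi\in R$ up to units;
* $|P/Q|_\infty=\exp(\deg P-\deg Q)$, with mass $1$;
* $|a|_z=|a(z)|$ for $z\in\Omega$, with Haar measure.

Unique factorization gives $\int\log|a|_v\,dv=0$ for every $a\in F^\times$.

**Heights on projective space.** Extend each $v$ to $\overline F$. Let $\sigma_1,\dots,\sigma_d$ be the $F$-embeddings $K\to\overline F$, repeated according to the inseparable degree. For $0\neq y\in K^{n+1}$ put
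$$\ell_v(y)=\sum_{j=1}^d\log\max_i|\sigma_jy_i|_v,\qquad h(y)=\int\ell_v(y)\,dv.$$
We use the elementary bound
$$|\alpha|_v\le\kappa_v\max_i|b_i|_v^{1/i}\quad\text{if}\quad\alpha^\nu+b_1\alpha^{\nu-1}+\dots+b_\nu=0,\tag{4}$$
where $\kappa_v=2$ on $\Omega$ and $\kappa_v=1$ elsewhere.

The function $v\mapsto\ell_v(y)$ is continuous on $\Omega$: express the $y_i$ in terms of a primitive element and use continuity of roots. It is integrable, by (4) applied to the nonzero $y_i$ and their inverses. The product formula for norms from $K$ to $F$ shows that $h$ is well defined on $\mathbb P^n(K)$. Clearly $h(y\otimes y')=h(y)+h(y')$.

**The Northcott property.** For coprime nonzero $P,Q\in R$,
$$\int\log^+|P/Q|_v\,dv=\int\log\max(|P|_v,|Q|_v)\,dv\ge\max(w(P),w(Q)).$$
So only finitely many $b\in F$ have $\int\log^+|b|_v\,dv\le c$. For $a\in K$, each coefficient $b$ of $\prod_j(T-\sigma_ja)\in F[T]$ satisfies
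$$\int\log^+|b|_v\,dv\le h(1:a)+d\log2.$$
So only finitely many $a\in K$ have $h(1:a)\le c$. Finally, if some coordinate of $y$ equals $1$, then $h(1:y_i)\le h(y)$ for every $i$. Hence $\mathbb P^n(K)$ has only finitely many points of height at most $c$.

**Line bundles.** Let $\varphi=(\varphi_0,\dots,\varphi_n)$ be sections generating $L$ on $Y$, and let $u$ be any finite tuple of sections of $L$. By Serre's finiteness theorem, $\bigoplus_{i\ge0}H^0(Y,iL)$ is a finite module over $K[\varphi]$. So each entry of $u$ satisfies a monic equation whose $i$-th coefficient is a form of degree $i$ in $\varphi$. By (4), $\ell_v(u(y))\le\ell_v(\varphi(y))+c_v$, where $c_v$ is integrable and independent of $y$. Thus
$$h(u(y))\le h(\varphi(y))+O(1)\qquad\text{wherever } u(y)\ne0.\tag{5}$$

For globally generated $L$, set $h_L=h\circ\varphi$. By (5), this is independent of $\varphi$ up to $O(1)$. It is additive and functorial, and it extends to all line bundles by taking differences. This proves (H1).

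For (H2), let $s$ be a section of $qL=L_1-L_2$, where $L_1$ and $L_2$ are generated by tuples $\varphi$ and $\psi$. Apply (5) with $u=s\psi$.

For (H3), embed $Y$ by a multiple of $L$ and use the Northcott property of projective space. ∎

## References

1. J. P. Bell, D. Ghioca, T. J. Tucker, *The dynamical Mordell–Lang problem for étale maps*, Amer. J. Math. 132 (2010), 1655–1675.
2. R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.
3. K. Mahler, *On some inequalities for polynomials in several variables*, J. London Math. Soc. 37 (1962), 341–344.
4. Y. Matsuzawa, L. Wang, *Arithmetic degrees and Zariski dense orbits of cohomologically hyperbolic maps*, arXiv:2212.05804.
5. A. Moriwaki, *Arithmetic height functions over finitely generated fields*, Invent. Math. 140 (2000), 101–142.
6. J. H. Silverman, *Rational points on K3 surfaces: a new canonical height*, Invent. Math. 105 (1991), 347–373.
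7. L. Wang, *Periodic points and arithmetic degrees of certain rational self-maps*, arXiv:2201.12750.
8. J. Xie, *Dynamical Mordell–Lang conjecture for birational polynomial morphisms on $\mathbb A^2$*, Math. Ann. 360 (2014), 457–480.
9. J. Xie, *The dynamical Mordell–Lang conjecture for polynomial endomorphisms of the affine plane*, Astérisque 394 (2017).
10. J. Xie, *Remarks on algebraic dynamics in positive characteristic*, arXiv:2107.03559.
11. J. Xie, *Algebraic dynamics and recursive inequalities*, arXiv:2402.12678.
12. J. Xie, S. Yang, *Height arguments toward the dynamical Mordell–Lang problem in arbitrary characteristic*, arXiv:2504.01563.
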